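# Invariants of binary forms are generated in nearly linear degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the joint invariants and covariants of any number of binary forms of degree at most $n$ are generated in degree $O(n\log^{14}n)$. This is optimal up to the power of the logarithm. The previous bound, due to Jordan (1876–79), was $n^6$.

## 1. Introduction

Let $G=\mathrm{SL}_2(\mathbb C)$ and let $V_n$ be the module of binary forms of degree $n$. For a finite-dimensional $G$-module $V$, let $\beta(V)$ be the least $d$ such that $\mathbb C[V]^G$ is generated in degree at most $d$. Put
$$\beta_n=\sup\{\beta(V_{n_1}\oplus\dots\oplus V_{n_p}) : p\ge1,\ n_i\le n\}.$$

**Previous results.** Gordan [Go] proved finite generation in 1868. Jordan [J] showed that the covariants of any system of forms of degree at most $n$, where $n\ge2$, are generated in degree at most $n^6$ and order at most $2n^2$; see [DK, KW]. Grace and Young [GY] lowered the bound on the *order* to $O(n\log n)$; see also [LO]. As far as I know, the exponent $6$ for the *degree* has not been improved, even for a single form. Derksen's bound for general reductive groups [D] does not improve it.

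Minimal generators are known only in small cases, such as those classified by Brouwer and Popoviciu [BP]. They note that finding generators is routine once a good degree bound is available, and they obtain such bounds case by case from systems of parameters.

We determine the growth of the degrees up to logarithmic factors.

**Theorem A.** There is an absolute constant $C$ such that, for all $n\ge3$,
$$n(\log_2n-2)\le\beta_n\le C\,n(\log n)^{14}.$$

**Theorem B.** There is an absolute constant $C$ such that, for all $n\ge3$,
$$n-1\le\beta(V_n)\le C\,n(\log n)^{11}.$$

The upper bounds are new. The lower bounds are known (compare [GY] and [BDP]); short proofs are in §7. The powers of the logarithm have not been optimized.

The covariants of $V$ are the invariants of $V\oplus V_1$, so Theorem A applies to them. Equivalently, the kernel of any linear locally nilpotent derivation with Jordan blocks of size at most $n+1$ is generated in degree $O(n\log^{14}n)$. Counting monomials, Theorem B shows that the number of generators of $\mathbb C[V_n]^G$, and hence the homological dimension studied in [BP], is at most $\exp O(n\log\log n)$.

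**The method.** A generator of degree $t$ gives an invariant $t$-linear form that vanishes on products of invariants. We substitute covariants into this form, keeping it nonzero.

- In §4 we bound the number of substituted covariants that behave like powers of linear forms.
- In §5 we show that iterated self-transvectants of polylogarithmic degree behave like such powers, have bounded order, or shrink the dimension of a finite module. This gives Theorem B.
- In §6 a determinantal identity removes the dependence on the number of forms.

Filtering by self-transvectants goes back to Gordan. The main new ingredients are Lemmas 5 and 7 and the dimension count in Proposition 6.

## 2. Primitive forms

The *order* of a $G$-module is its largest weight. We write $X\ll Y$ if $X\le CY$ for an absolute constant $C$.

View $V_a\otimes V_b$ as the forms of bidegree $(a,b)$ in $x,y\in\mathbb C^2$, and write $[xy]=\det(x,y)$. In the Clebsch–Gordan decomposition
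$$V_a\otimes V_b=\bigoplus_{k=0}^{\min(a,b)}V_{a+b-2k},$$
the multiples of $[xy]^k$ form the sum of the summands of index at least $k$. The component of $[xy]^kg(x,y)$ in the summand of index $k$ is identified with $g(x,x)$. We also identify $V_a$ with the polynomials of degree at most $a$ in one variable $z$, with raising operator $\partial=d/dz$.

**Definition.** An invariant linear form $\varphi$ on a tensor product $U_1\otimes\dots\otimes U_t$ of $G$-modules is *primitive* if it vanishes on
$$\Big(\bigotimes_{i\in I}U_i\Big)^G\otimes\bigotimes_{i\notin I}U_i$$
for every nonempty proper subset $I$. We call the $U_i$ its *factors*.

Suppose $\mathbb C[V]^G$ needs a generator of degree $t$. Choose a nonzero linear form on the invariants of degree $t$ that vanishes on products of invariants of positive degree. Composing with the Reynolds operator and multiplication gives a nonzero symmetric primitive form on $(V^*)^{\otimes t}$. So we must bound the number of factors of a nonzero primitive form.

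**Substitution.** Put $S=\operatorname{Sym}(\bigoplus U_i)$, and extend $\varphi$ to $S$ by zero outside multidegree $(1,\dots,1)$. A *covariant* is a $G$-map $F$ from a $G$-module to a homogeneous component of $S$ of positive degree. Its order is that of its source.

If $\varphi$ is primitive, then $\varphi(fg)=0$ whenever $f,g$ have no constant term and $f$ is invariant. Hence, for any covariants $F_1,\dots,F_s$, the form
$$u_1\otimes\dots\otimes u_s\longmapsto\varphi\big(F_1(u_1)\cdots F_s(u_s)\big)$$
is again primitive. If it is nonzero, then $s\le t$.

The next lemma supplies the matrices of small rank used in §§5 and 6.

**Lemma 1.** Fix $N$. For $a\le N$ with $a\equiv N\pmod 2$, and even $b\ge N-a$, there are $G$-maps $T^a:V_b\to\operatorname{Hom}(V_N,V_a)$ with the following property. For $u\in V_b$ and $v\in V_{b'}$, the tensor
$$\omega(u,v)=\big(T^a(u)\otimes T^{a'}(v)\big)[xy]^N\in V_a\otimes V_{a'}$$
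equals $\iota(uv)$ modulo summands of order less than $b+b'$. Here $\iota:V_{b+b'}\to V_a\otimes V_{a'}$ is a $G$-map, and it is nonzero exactly when $b+b'\le a+a'$.

*Proof.* Put $s=(b+N-a)/2$. The map $\partial^s:V_N\to V_a$ commutes with $\partial$ and has weight $b$. Let $T^a$ send a highest weight vector to it.

The map $\omega$ is equivariant on $V_b\otimes V_{b'}$, so it has the stated form for some $\iota$. On highest weight vectors it gives $\pm\partial_z^s\partial_w^{s'}(z-w)^N$. This is nonzero exactly when $s+s'\le N$, that is, when $b+b'\le a+a'$. ∎

Since $[xy]^N$ is a sum of $N+1$ simple tensors, any matrix $(\omega(u_i,v_j))$ factors as a product of two matrices with inner dimension $N+1$. This remains true when $a,b$ vary with the row and $a',b'$ vary with the column.

## 3. Two classical lemmas

A highest weight vector in $U_1\otimes\dots\otimes U_t$ is *reducible* if it is a sum of tensors $p'\otimes p''$, where $p',p''$ are highest weight vectors on complementary nonempty sets of factors.

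By Jordan's theorem there is a number $\delta(a)$ such that all highest weight vectors are reducible when the $U_i$ have order at most $a$ and $t>\delta(a)$. We use this only for $a\le8000$.

For $n\ge1$ put $\lambda(n)=n(\log_2n+3)$. The next lemma is a slightly weaker form of the Grace–Young bound. We include a proof, whose last step is Stroh's argument for perpetuants (see [KP]).

**Lemma 2.** If all $U_i$ have order at most $n$, every highest weight vector of weight greater than $\lambda(n)$ is reducible.

*Proof.* Suppose some highest weight vector of weight $m$ is not reducible. Consider tensor products $V_{n_0}\otimes\dots\otimes V_{n_s}$, with $n_0\le3n$ and $n_1,\dots,n_s\le n$, whose highest weight vectors of weight $m$ carry a nonzero linear form $\theta$ vanishing on the reducible ones. Choose one with $s$ minimal. If $s=0$ then $m\le3n$, so assume $s\ge1$.

Let $P$ be the ring of translation-invariant polynomials in $z_0,\dots,z_s$. The highest weight vectors span
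$$B=\{f\in P:\deg_{z_i}f\le n_i\text{ for all }i\},$$
and weight $m$ corresponds to degree $w=(\sum n_i-m)/2$. Extend $\theta$ by zero in the other degrees.

By minimality, we cannot replace two factors by a summand of their tensor product, of permitted order, and keep $\theta$ nonzero. Therefore $n_0>2n$. For the same reason, $\theta$ kills the elements of $B$ divisible by
$$g_{ij}=(z_i-z_j)^{k_{ij}},\qquad k_{ij}=\lceil\min(n_i,n_j)/2\rceil .$$
In particular all $k_{ij}\ge1$. We claim that $\theta$ extends to a form on $P$ that kills the ideal generated by all the $g_{ij}$.

Call a spanning tree on $\{0,\dots,s\}$ a *spider* if it consists of three paths, possibly empty, issuing from $0$. In a spider $T$ we have $\sum_{e\ni i}k_e\le n_i+1$ at every vertex $i$. Let $\mathfrak b_T=(g_e:e\in T)$. The monomials in the edge differences with exponents less than $k_e$ form a basis of $P/\mathfrak b_T$, and they lie in $B$.

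On $(\mathbb P^1)^{s+1}$, the sections $g_e$ for $e\in T$ cut out a complete intersection $Y$ supported on the small diagonal. Twist its Koszul complex by $\mathcal O(n_0,\dots,n_s)$. All terms are sums of line bundles with every degree at least $-1$, so they have no higher cohomology. Thus every section vanishing on $Y$ is a sum of sections divisible by the $g_e$.

An element of $B\cap\mathfrak b_T$ vanishes on $Y$, because $Y$ is irreducible and has no embedded points. By complete reducibility, it is a sum of elements of $B$ divisible by the $g_e$. So $\theta$ has a unique extension $\theta_T$ to $P$ that kills $\mathfrak b_T$.

Let $T'$ arise from $T$ by moving the last vertex of one path to the end of another, with new edge $e'$. The product of $g_{e'}$ with any of the basis monomials above lies in $B$, so $\theta$ kills it. Hence $\theta_T$ kills $\mathfrak b_{T'}$, and $\theta_T=\theta_{T'}$. Such moves connect all spiders, and every edge lies in some spider. The claim follows. We write $\theta$ for the extension.

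Let $I\subseteq\{1,\dots,s\}$ be nonempty, and let $P_I$ be the translation-invariant polynomials in the variables indexed by $I$. Reducing along a path through $I$ and a path through its complement $I^c$ shows that $\theta$ kills
$$P_IP_{I^c}=\ker\Big(\sum_{i\in I}\partial_i\Big).$$
So the nonzero polynomial $\theta\big((\sum_{i\ge1}\xi_i(z_i-z_0))^w\big)$, of degree $w$ in $\xi$, is divisible by every $\sum_{i\in I}\xi_i$. Thus $w\ge2^s-1$, and
$$m\le(s+3)n-2(2^s-1)\le\lambda(n).\qquad∎$$

The next lemma combines Gordan's argument for joint covariants with Lambert's bound [L] for a linear Diophantine equation.

**Lemma 3.** Let $\varphi\ne0$ be primitive, and let $a,b\ge1$. Let $I$ be a nonempty set of factors of order at most $a$, and suppose the other factors have order at most $b$. Let $m$ be least such that $\varphi$ is nonzero on the $V_m$-isotypic part of $\bigotimes_{i\in I}U_i$, tensored with the other factors. Then
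$$m\le\lambda(a)\lambda(b),\qquad |I|\le\delta(a)\lambda(b).$$

*Proof.* We have $\varphi(p\otimes q)\ne0$ for some highest weight vector $p$ of weight $m$ on $I$ and some lowest weight vector $q$ of weight $-m$ on the other factors. We may take $p=p_1\otimes\dots\otimes p_s$ and $q=q_1\otimes\dots\otimes q_{s'}$ with no $p_i$ or $q_j$ reducible. Their weights are $\alpha_i$ and $-\alpha_j'$, where $0\le\alpha_i\le\lambda(a)$ and $0\le\alpha'_j\le\lambda(b)$.

No nonempty proper subfamily of these vectors has total weight zero. Suppose one does. Write $p=p'\otimes p''$ and $q=q'\otimes q''$ accordingly, with weights $m',m'',-m',-m''$. Restrict $\varphi$ to the tensor product of the four irreducible modules that these vectors generate. By minimality of $m$ and invariance, the restriction factors through multiplication onto $V_m\otimes V_m$. It is therefore nonzero on the product of the invariants $[xy]^{m'}$ and $[xy]^{m''}$. This contradicts primitivity.

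If $s'=0$, it follows that $s=1$ and $m=0$. Otherwise all $\alpha_i$ and $\alpha'_j$ are positive. Starting from $0$, add an unused $\alpha_i$ when the current sum is at most $0$, and otherwise subtract an unused $\alpha'_j$. The sums before the successive steps are distinct. Those before an addition lie in $(-\lambda(b),0]$ and exceed $-\max\alpha_j'$. Hence $s\le\max\alpha'_j\le\lambda(b)$, which gives both bounds. ∎

## 4. Powers of linear forms

**Proposition 4.** Let $\varphi\neq0$ be primitive, with $t$ factors of order at most $n$. Let $\ell\ge\log_2(2nt)$ be an integer, and put $\rho=27\ell$. Call a set of $\rho$ factors a *packet* if they all equal some $V_m$ with $m\ge1$, and $\varphi$ factors through the multiplication $V_m^{\otimes\rho}\to V_{\rho m}$. Then any family of disjoint packets has size $O(n\ell^4)$.

*Proof.* There are at most $\ell$ dyadic ranges of orders. So it suffices to show $q\ll n\ell^3$ for $q\ge1$ packets with orders $m_1,\dots,m_q\in[\mu,2\mu)$, where $\mu$ is a power of $2$.

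Regard $\varphi$ as a form on $\bigotimes_iV_{\rho m_i}$ tensored with the remaining factors. Let $x_i\in\mathbb C^2$ be the variable of the $i$th packet, and put $[ij]=[x_ix_j]$. Call a multihomogeneous polynomial in the $x_i$ *null* if $\varphi$ kills all its multiples. Put $h=3\mu$.

*Triangles.* For distinct $i,j,k$, the polynomial $([ij][jk][ik])^h$ is null. Indeed, it is divisible by
$$[ij]^{m_i+m_j-m_k}[jk]^{m_j+m_k-m_i}[ik]^{m_i+m_k-m_j},$$
which lifts to an invariant of six factors, two from each packet.

*Transitivity.* Let $i,j,k$ be distinct, let $\Gamma$ have degree at most $h\ell$ in $x_j$, and let $a+b\le h\ell$. If $\Gamma[ij]^a$ and $\Gamma[jk]^b$ are null, then so is $\Gamma[ik]^{a+b}$. To see this, note that any multiplier of complementary multidegree has degree at least $a+b$ in $x_j$. Apply $a+b$ times the identity
$$[ik]\,L(x_j)=[ij]\,L(x_k)+[jk]\,L(x_i),$$
valid for every linear form $L$, and expand.

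*A maximal forest.* Let $B_0$ be a single vertex. Form the rooted tree $B_{j+1}$ by joining the roots of two copies of $B_j$ and keeping one as root. Then $B_j$ has $2^j$ vertices, and its depth and maximum degree are $j$. At least half of its vertices have even depth.

Consider spanning forests on $\{1,\dots,q\}$ whose components are such trees and for which
$$\Gamma=\prod_{\text{edges }ij}[ij]^h$$
is not null. The edgeless forest qualifies. Choose one with the most edges.

For some $j<\ell$, the components of type $B_j$ contain at least $q/\ell$ vertices. Let $E$ be the set of their vertices of even depth, so that $|E|\ge q/(2\ell)$. If $i,k$ are two of their roots, then $\Gamma[ik]^h$ is null by maximality. If $k$ is the grandparent of $i$, it is null by the triangle property. Any two vertices of $E$ are joined by a path of at most $\ell$ such steps. Transitivity gives
$$\Gamma[ik]^{h\ell}\text{ is null for all distinct }i,k\in E.\tag{1}$$

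*Substitution.* For each edge $ij$, use three factors from each of the two packets to form one new factor
$$[ij]^h\,(V_{3m_i-h}\otimes V_{3m_j-h}),$$
of order at most $6n$. For each $i\in E$, use $24\ell$ further factors to form $V_{a_i}$, where $a_i=24\ell m_i$. There are enough factors, since $\rho=27\ell$. Leave all other factors alone.

Products of the resulting factors span the multiples of $\Gamma$, so the new primitive form $\varphi'$ is nonzero. By (1), it kills the summands of $V_{a_i}\otimes V_{a_j}$ of index at least $h\ell$, for distinct $i,j\in E$.

*The Casimir operator.* Let $Z\subseteq(\bigotimes_{i\in E}V_{a_i})^*$ be the submodule obtained from $\varphi'$ by evaluating the other factors. Normalize the Casimir operator to act on $V_m$ by $m(m+2)$. It is self-adjoint for an $\mathrm{SU}(2)$-invariant Hermitian product. In terms of the Casimir operators of single factors and of pairs, the total one is
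$$\sum_iC_i+\sum_{i<j}(C_{ij}-C_i-C_j).$$
We have $a_i\ge8h\ell$. So on a summand of index $k<h\ell$, the operator $C_{ij}-C_i-C_j$ has eigenvalue
$$2a_ia_j-4k(a_i+a_j)+4k(k-1)\ge a_ia_j.$$
Put $\sigma=\sum a_i$. Every $V_m\subseteq Z$ therefore satisfies $m(m+2)\ge\sigma^2/2+2\sigma$, and hence $m\ge\sigma/2$. Lemma 3 now gives
$$12\ell\mu|E|\le\sigma/2\le\lambda(48\ell\mu)\,\lambda(6n).$$
Thus $|E|\ll n\ell^2$ and $q\ll n\ell^3$. ∎

## 5. Iterated self-transvectants

Let $F:V_a\to S$ be a covariant. Its *self-transvectant* $F^{[k]}:V_{2a-2k}\to S$ is the restriction of $u\otimes v\mapsto F(u)F(v)$ to the summand of index $k$. It is zero for odd $k$. The *coefficients* of a covariant are its values on monomials.

**Lemma 5.** Let $F$ have order $a$, and put $H=F^{[j]}$ and $K=H^{[k]}$. Let $\mathcal M$ be a finite-dimensional module over the algebra generated by the coefficients of $F$. Suppose $\mathcal M$ is annihilated by the coefficients of all $F^{[j']}$ with $j'>j$ and all $H^{[k']}$ with $k'>k$. Then every coefficient $c$ of $K$ satisfies
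$$(k+1)(\operatorname{ord}K)^2\,\dim c\mathcal M\le16(a+1)^2\dim\mathcal M .$$

*Proof.* Put $M=\operatorname{ord}H$, which is even, and $q=M-k$, so that $\operatorname{ord}K=2q$. Apply Lemma 1 with $N=a=a'$. Let $\gamma(u,v)$ be the image of $\omega(u,v)$ under $F\otimes F$ followed by multiplication.

Let $\alpha,\alpha'\in[0,M]$ be even, and let $u\in V_\alpha$ and $v\in V_{M-\alpha'}$. On $\mathcal M$, the element $\gamma(u,v)$ acts as zero if $\alpha<\alpha'$. If $\alpha=\alpha'$, it acts as $H(uv)$ times a nonzero scalar depending only on $\alpha$.

Extend $\gamma$ to forms in two sets of variables by
$$\gamma_2(u\otimes u',v\otimes v')=\gamma(u,v)\,\gamma(u',v').$$
Every matrix of values of $\gamma_2$ factors with inner dimension $(a+1)^2$. Its image on a direct sum of copies of $\mathcal M$ therefore has dimension at most $(a+1)^2\dim\mathcal M$. We construct a large triangular matrix of this kind.

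Write $c=K(w)$, with $w$ a monomial. Index rows and columns by the triples $(\alpha,\beta,i)$ with
$$0\le i\le k,\qquad\alpha,\beta\in[i,i+q],\qquad\alpha,\beta\text{ even}.$$
Their number $T$ is at least $(k+1)q^2/4$. For each triple, choose monomials $u(x,y)$ and $v(x,y)$ of bidegrees $(\alpha-i,\beta-i)$ and $(q-\alpha+i,q-\beta+i)$ with $u(x,x)v(x,x)=w$. Label the row by $[xy]^iu$ and the column by $[xy]^{k-i}v$. These labels have bidegrees $(\alpha,\beta)$ and $(M-\alpha,M-\beta)$.

Consider the action on $\mathcal M$ of the entry in row $(\alpha,\beta,i)$ and column $(\alpha',\beta',i')$. It is zero if $\alpha<\alpha'$ or $\beta<\beta'$. If $(\alpha,\beta)=(\alpha',\beta')$, it is a nonzero scalar times the image under $H\otimes H$ of the product of the labels. That product is divisible by $[xy]^{k+i-i'}$. So the entry is zero for $i>i'$, and is a nonzero scalar times $c$ for $i=i'$.

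In the lexicographic order of $(\alpha,\beta,-i)$, the matrix is thus triangular, with nonzero multiples of $c$ on the diagonal. Its image has dimension at least $T\dim c\mathcal M$. ∎

A *block* of a primitive form $\varphi$ is a set of factors, all equal to some $V_m$, in which $\varphi$ is symmetric. Its *size* is the number of factors. Embed $V_m$ diagonally in the sum of these factors, and let $Q\subseteq S$ be the product of all the other factors. The *cost* of the block is
$$\log\dim\Big(\operatorname{Sym}(V_m)\big/\{f:\varphi(f\cdot\operatorname{Sym}(V_m)\cdot Q)=0\}\Big).$$
A block of size $p$ has cost at most $(m+1)\log(p+1)$. A nonzero substitution in the other factors preserves the block and does not increase its cost.

**Proposition 6.** Let $\varphi\ne0$ be primitive, with $t$ factors of order at most $n$, and let $\ell\ge\log_2(2nt)$. If a family of disjoint blocks has total size $d$ and total cost $\kappa$, then
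$$d\ll(\ell\kappa+n\ell^5)\,\ell^{5.2}.$$

*Proof.* We may assume that $\ell$ is an integer with $\ell\ge\log_2(16nt)$. Put $\rho=27\ell$.

Let $S_0\subseteq S$ be generated by the diagonal modules of the blocks, and let $Q$ be the product of the factors outside the blocks. Put
$$A=S_0\big/\{f:\varphi(fS_0Q)=0\}.$$
This algebra is nonzero, because $\varphi$ is symmetric in each block. It is a quotient of the tensor product of the algebras defining the costs, so $\log\dim A\le\kappa$.

*Step 1: a forest of covariants.* The roots are the diagonal embeddings, one for each block. Call a node *low* if its order is at most $8000$. Call a node $K=H^{[k]}$, where $H$ is a child of $F$, *small* if
$$(k+1)(\operatorname{ord}K)^2\ge24(\operatorname{ord}F+1)^2 .$$
Low nodes and small nodes are leaves. Every other node $F$ is *interior*, and its children are the $F^{[k]}$ with $k\ge2$ even.

Take four successive interior nodes, with orders $n_0,\dots,n_3$, where $n_{i+1}=2n_i-2k_i$. The last two are not small, so
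$$(k_1+1)n_2^2<25n_0^2,\qquad(k_2+1)n_3^2<25n_1^2.\tag{2}$$
If $k_1<n_1/10$ and $k_2<n_2/10$, then $n_3>3.24\,n_1$. Since $k_2\ge2$, this contradicts (2). There remain two cases.

- If $k_1\ge n_1/10$, then $k_1\ge n_2/20$, so $n_3^3\le8n_2^3<4000n_0^2$.
- If $k_2\ge n_2/10$, then $k_2\ge n_3/20$, so $n_3^3<500n_1^2\le2000n_0^2$.

In both cases
$$n_3/4000<(n_0/4000)^{2/3}.$$
Interior nodes have order greater than $8000$. So an interior node at depth $3j$ has order at most $n$ and satisfies $(3/2)^j\le\ell$. It follows that the forest is finite and that every node has order at most $8n$. Since $\log8/\log(3/2)<5.2$, every node has degree $O(\ell^{5.2})$.

*Step 2: an extremal product.* List the nodes as $F_1,F_2,\dots$, one tree at a time. To list the subtree of a node $F$, first list the subtrees of its children $F^{[k]}$ in decreasing order of $k$, and then list $F$.

Let $W_i$ be the image of $F_i$. Choose the lexicographically largest vector $(r_i)$ such that
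$$\prod_iW_i^{r_i}\ne0\quad\text{in }A.$$
This product is annihilated in $A$ by the images of the roots, which generate $A$. Hence $\varphi(Q\prod W_i^{r_i})\ne0$, and
$$d=\sum r_i\deg F_i\ll\ell^{5.2}\sum r_i .\tag{3}$$
Substituting $r_i$ copies of each $F_i$, and keeping the factors of $Q$, gives a nonzero primitive form $\varphi'$. We bound $\sum r_i$ in three parts.

*Step 3: small nodes, and nodes with $r_i<\rho$.* Choose coefficients $c_1,c_2,\dots$ whose product is nonzero in $A$, taking first $r_1$ coefficients of $F_1$, then $r_2$ of $F_2$, and so on. Put $\mathcal M_j=c_1\cdots c_jA$.

Suppose $c_j$ is one of the chosen coefficients of $F_i$. By maximality, $\mathcal M_{j-1}$ is annihilated by every $W_{i'}$ with $i'<i$, and by $W_i^{r_i+1}$.

If $F_i$ is small, our ordering ensures that Lemma 5 applies to $\mathcal M_{j-1}$. It gives $\dim\mathcal M_j\le\frac23\dim\mathcal M_{j-1}$. If $r_i<\rho$, then $c_j^\rho\mathcal M_{j-1}=0$, so the kernel of $c_j$ on $\mathcal M_{j-1}$ has dimension at least $\dim\mathcal M_{j-1}/\rho$. In either case
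$$\dim\mathcal M_j\le(1-1/\rho)\dim\mathcal M_{j-1}.$$
All the $\mathcal M_j$ are nonzero. So these nodes together contribute at most $\rho\kappa$ to $\sum r_i$.

*Step 4: low nodes.* By Lemma 3 applied to $\varphi'$, these contribute at most $\delta(8000)\lambda(8n)\ll n\ell$.

*Step 5: interior nodes with $r_i\ge\rho$.* All children of $F_i$ precede it. By maximality, $\varphi'$ kills the multiples of $[xy]$ in any two of the $r_i$ factors belonging to $F_i$. These relations allow variables to be exchanged between factors, so they span the kernel of multiplication.

The node therefore supplies $\lfloor r_i/\rho\rfloor\ge r_i/(2\rho)$ disjoint packets. By Proposition 4, these nodes contribute $O(\rho n\ell^4)=O(n\ell^5)$.

Thus $\sum r_i\ll\ell\kappa+n\ell^5$, and (3) finishes the proof. ∎

**Proof of the upper bound in Theorem B.** A generator of degree $d$ gives a primitive form that consists of one block, of cost at most $(n+1)\log(d+1)$. Proposition 6 gives $d\ll n(\log2nd)^{10.2}$. Hence $d\ll n(\log n)^{10.2}$. ∎

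## 6. Arbitrarily many forms

A set of factors of $\varphi$ has *gap* $g$ if, for any two distinct factors $U_i,U_j$ in the set, $\varphi$ kills every summand $V_m\subseteq U_i\otimes U_j$ with $m<g$. We show that a gap produces blocks of low cost.

**Lemma 7.** Let $\varphi\ne0$ be primitive with $t$ factors. Let $N,\Delta\ge1$ and $\ell\ge\log_2(2Nt)$. Let $\mathcal C$ be a set of irreducible factors with gap $100\Delta$, whose orders are at most $N$, have the same parity, and differ by at most $\Delta$.

Then some substitution in the factors of $\mathcal C$ gives a nonzero primitive form whose new factors have order $O(N)$ and include disjoint blocks of total size $d$ and total cost $\kappa$, with
$$|\mathcal C|\ll\ell(d+N),\qquad\kappa\ll\ell N^3/\Delta^2 .$$

*Proof.* We may assume that $|\mathcal C|\ge2$ and that $N$ is the largest order in $\mathcal C$. Split $\mathcal C$, apart from at most one factor, into sets $X$ and $Y$ of equal size.

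*Step 1: an extremal matching.* A *matching* is a bijection $X\to Y$ together with a summand $V_m\subseteq U_i\otimes U_j$ for each matched pair. Among the matchings on which $\varphi$ is nonzero, choose one with $\sum m$ minimal and, subject to that, with $\sum m^2$ maximal.

Its orders $m$ are even and lie in $[100\Delta,2N]$. So there is an $M$ in this interval such that the number $P$ of pairs with order in $[M,1.01M]$ satisfies $|\mathcal C|\ll\ell P$. Put
$$g=\lfloor M/20\rfloor,\qquad p=\lfloor P/(2g)\rfloor,\qquad r=\lceil2(N+1)/g\rceil\ll N/M .$$
If $p=0$, we can take $d=0$. Assume $p\ge1$.

At most $g$ different orders occur among the $P$ pairs. We can therefore select $g$ disjoint groups of $p$ pairs, such that all pairs in group $\gamma$ have the same order $m_\gamma$. Number the groups so that $m_1\le\dots\le m_g$. Let $X_\gamma\subseteq X$ and $Y_\gamma\subseteq Y$ be the factors in group $\gamma$.

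Choose even integers $b_1>\dots>b_g$ in $[M/4,M/2]$, and put $b'_\gamma=m_\gamma-b_\gamma$. Then $b'_1<\dots<b'_g$, and $b'_\gamma\ge b_\gamma\ge\Delta$.

For $i\in X_\gamma$ and $j\in Y_\gamma$, let $h_{ij}:V_{m_\gamma}\to U_iU_j\subseteq S$ be the map $\iota$ of Lemma 1 for $(b_\gamma,b'_\gamma)$. Let $H_\gamma$ be the sum of the images of these maps. Let $D_\gamma$ be the span of the $(r+1)$-minors of the matrix
$$\big(h_{ij}(uv)\big),\qquad\text{rows }(i,u)\in X_\gamma\times V_{b_\gamma},\quad\text{columns }(j,v)\in Y_\gamma\times V_{b'_\gamma}.\tag{4}$$
Then $D_\gamma$ is a $G$-module of order at most $(r+1)m_\gamma\ll N$.

Let $Q$ be the product of the summands of the unselected pairs and all unmatched factors. For a set $\mathcal B$ of groups, put
$$\Pi_{\mathcal B}=Q\prod_{\gamma\in\mathcal B}D_\gamma H_\gamma^{\,p-r-1}\prod_{\gamma\notin\mathcal B}H_\gamma^{\,p},$$
where a negative power means zero. Then $\varphi(\Pi_\emptyset)\ne0$.

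*Step 2: a determinantal identity.* We claim that $\varphi(\Pi_{\mathcal B})=0$ if $|\mathcal B|(r+1)>N+1$.

Take one minor for each $\gamma\in\mathcal B$, multiplied by values of the $h_{ij}$ and by an element of $Q$. Since $\varphi$ is supported in multidegree $(1,\dots,1)$, we may assume that each factor $U_i$ occurs exactly once.

Collect all the rows $(i,u)$ and all the columns $(j,v)$ of these minors. Form the square matrix with entries $\omega(u,v)\in U_iU_j$. Its size exceeds $N+1$, so its determinant is zero. Expand this determinant, multiply by the remaining terms of the product, and apply $\varphi$.

Each permutation gives a bijection $X\to Y$. An entry with row in group $\gamma$ and column in group $\gamma'$ lies in summands of order at most $b_\gamma+b'_{\gamma'}$. The sum of these upper bounds is the same for every permutation. By minimality of $\sum m$, only the components of order exactly $b_\gamma+b'_{\gamma'}$ contribute.

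The $b_\gamma$ strictly decrease and the $b'_\gamma$ strictly increase. By the rearrangement inequality, $\sum(b_\gamma+b'_{\gamma'})^2$ is strictly larger for a permutation that mixes groups than for one that preserves them. By maximality of $\sum m^2$, permutations that mix groups contribute zero. The other permutations sum to the original product of minors. This proves the claim.

Choose $\mathcal B$ maximal with $\varphi(\Pi_{\mathcal B})\ne0$. Then $|\mathcal B|\le g/2$. For $\gamma\in\mathcal B$, take $D_\gamma$ and the $p-r-1$ copies of $H_\gamma$ as new factors. Do the same with the summands of the unselected pairs. Call the groups outside $\mathcal B$ *good*.

*Step 3: each good group needs few covariants.* Fix a good group, and drop the subscript from $m_\gamma,b_\gamma,b_\gamma'$. Put $E=\mathbb C^{X_\gamma}$ and $E'=\mathbb C^{Y_\gamma}$. The $h_{ij}$ define a homomorphism
$$R=\operatorname{Sym}(V_m\otimes E\otimes E')\longrightarrow S.$$
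Let $J\subseteq R$ be generated by the $(r+1)$-minors of (4), read as a matrix over $R$. This ideal is stable under $\mathrm{GL}(E)\times\mathrm{GL}(E')$. By maximality of $\mathcal B$, the restriction of $\varphi$ to $\Pi_{\mathcal B}$ factors through $(R/J)_p$ in this group.

We have $m+1\le5(b+1)\le5(b'+1)$. So there are five monomials of degree $b$ such that every monomial of degree $m$ is divisible by one of them. The same holds for degree $b'$.

Consider the matrix $(h_{ij}(w))$ with rows $i$ and columns $(j,w)$, where $w$ is a monomial. Among any $5r+1$ columns, some $r+1$ have monomials $w$ with a common divisor of degree $b$. Laplace expansion along these columns shows that every $(5r+1)$-minor lies in $J$. The same argument applies with $E$ and $E'$ exchanged.

Recall Cauchy's formula $\operatorname{Sym}(E\otimes Z)=\bigoplus_\nu\mathbf S_\nu E\otimes\mathbf S_\nu Z$. The ideal of $(k+1)$-minors is the sum of the terms in which $\nu$ has more than $k$ rows [DEP]. Hence only modules $\mathbf S_\nu E\otimes\mathbf S_{\nu'}E'$ with at most $5r$ rows in each partition occur in $R/J$. Each of them is spanned by translates of its highest weight vector. So $R/J$ is spanned by the images of the subalgebras
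$$\operatorname{Sym}(V_m\otimes E_0\otimes E_0'),\qquad\dim E_0,\ \dim E_0'\le5r.$$

For each good group, choose such subspaces, bases of them, and a multidegree, keeping $\varphi$ nonzero. The group is then replaced by at most $25r^2$ covariants $F:V_m\to S$, repeated a total of $p$ times. The copies of each $F$ form a block. The total size of these blocks is $d\ge gp/2\ge P/4-g/2$, so $|\mathcal C|\ll\ell(d+N)$.

*Step 4: the cost.* Let $f_0,\dots,f_m$ be the coefficients of one such $F$. The algebra defining its cost vanishes in degrees above $p$. In this algebra, the $(r+1)$-minors of the Hankel matrix $(f_{i+j})$, with $0\le i\le b$ and $0\le j\le b'$, are zero, because they lie in $J$.

We claim that the algebra is spanned by monomials involving at most $5r$ distinct variables. If $r>b$ this is clear, since then $m+1\le5r$.

Suppose $r\le b$. Any $2r+1$ distinct indices contain indices $a_0<\dots<a_r$ with consecutive differences at least $2$. Put
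$$i_s=s+\min(a_s-2s,\ b-r),\qquad j_s=a_s-i_s.$$
These sequences strictly increase, in $[0,b]$ and $[0,b']$ respectively. So $f_{a_0}\cdots f_{a_r}$ is the diagonal term of a minor. Every other term of that minor has a smaller sum of squared indices. Repeated rewriting leaves only monomials in at most $2r$ distinct variables, which proves the claim.

Each block therefore has cost at most $5r\log((m+1)(p+1))\ll r\ell$. The total cost is
$$\kappa\ll gr^3\ell\ll\ell N^3/M^2\le\ell N^3/\Delta^2.\qquad∎$$

**Proposition 8.** Let $\varphi\ne0$ be primitive, with $t$ factors of order at most $n$. Let $\ell\ge\log_2(2nt)$ and $1\le\Delta\le N\le n$. A set $I$ of irreducible factors of order at most $N$ with gap $100\Delta$ satisfies
$$|I|\ll(n+N^4/\Delta^3)\,\ell^{11.2}.$$

*Proof.* Divide $I$ into $O(N/\Delta)$ sets of the kind considered in Lemma 7, and apply that lemma to each in turn. A substitution in one set preserves the gaps of the others. It also preserves the blocks already constructed, without increasing their costs.

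We obtain a nonzero primitive form with factors of order $O(n)$, and blocks of total size $d$ and total cost $\kappa$, where
$$|I|\ll\ell(d+N^2/\Delta),\qquad\kappa\ll\ell N^4/\Delta^3 .$$
Now apply Proposition 6. ∎

**Proof of the upper bound in Theorem A.** Let $\varphi\ne0$ be primitive, with $t$ factors of order at most $n$. We may take the factors irreducible. Put $\ell=\log_2(2nt)$ and $N_0=n$. While $N_j>100$, define
$$N_{j+1}=\max\Big(100,\ \tfrac12(N_j^4/n)^{1/3}\Big).$$
As long as $N_j>100$, we have $8n/N_j=8^{(4/3)^j}$. Since $\log2/\log(4/3)<2.5$, the sequence stops at an index $J$ with $2^J\ll\ell^{2.5}$.

Initially all $t_0=t$ factors are *active*. At stage $j<J$ there are $t_j$ active factors, all of order at most $N_j$. Replace a pair of them by a summand of their tensor product of order less than $N_{j+1}$, keeping the form nonzero. Repeat this on the unpaired active factors for as long as possible. The new factors are the active factors of stage $j+1$.

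The unpaired active factors have gap $N_{j+1}$. Apply Proposition 8 to them with $N=N_j$ and $\Delta=N_{j+1}/100$. Since $N^4/\Delta^3\ll n$, this gives
$$t_j\le2t_{j+1}+O(n\ell^{11.2}).$$
At the last stage, Lemma 3 gives $t_J\le\delta(100)\lambda(n)\ll n\ell$. Therefore
$$t\ll2^Jn\ell^{11.2}\ll n(\log2nt)^{13.7},$$
and so $t\ll n(\log n)^{13.7}$. ∎

## 7. The lower bounds

The form $x^n+xy^{n-1}$ has nonzero discriminant, so some homogeneous generator of $\mathbb C[V_n]^G$ is nonzero on it. By torus invariance, the restriction of this generator to the forms $ax^n+bxy^{n-1}$ involves only monomials $a^ib^j$ with $ni=(n-2)j$. Its degree is therefore a positive multiple of $(2n-2)/\gcd(n,2)$. Hence $\beta(V_n)\ge n-1$.

For systems of forms, put $s=\lfloor\log_2n\rfloor$ and $w=2^s-1<n$. Every translation-invariant form of degree $w$ in $z_0,\dots,z_s$ is a highest weight vector of $V_n^{\otimes(s+1)}$. On these vectors, the linear form
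$$\prod_{\emptyset\ne I\subseteq\{1,\dots,s\}}\ \sum_{i\in I}\partial_i$$
is nonzero and kills the reducible ones. So $V_n^{\oplus(s+1)}$ has an indecomposable covariant of order $(s+1)n-2w\ge n(\log_2n-2)$. It corresponds to an indecomposable invariant of $V_n^{\oplus(s+1)}\oplus V_1$ of at least that degree. This completes the proofs of Theorems A and B. ∎

It remains open whether $\beta_n=O(n\log n)$ and whether $\beta(V_n)=O(n)$.

## References

[BDP] A. E. Brouwer, J. Draisma, M. Popoviciu, *The degrees of a system of parameters of the ring of invariants of a binary form*, arXiv:1404.5722.

[BP] A. E. Brouwer, M. Popoviciu, *$\mathrm{SL}_2$-modules of small homological dimension*, arXiv:1102.4250.

[D] H. Derksen, *Polynomial bounds for rings of invariants*, Proc. Amer. Math. Soc. 129 (2001), 955–963.

[DEP] C. De Concini, D. Eisenbud, C. Procesi, *Young diagrams and determinantal varieties*, Invent. Math. 56 (1980), 129–165.

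[DK] H. Derksen, H. Kraft, *Constructive invariant theory*, Sémin. Congr. 2, Soc. Math. France (1997), 221–244.

[Go] P. Gordan, *Beweis, dass jede Covariante und Invariante einer binären Form eine ganze Function mit numerischen Coefficienten einer endlichen Anzahl solcher Formen ist*, J. Reine Angew. Math. 69 (1868), 323–354.

[GY] J. H. Grace, A. Young, *The Algebra of Invariants*, Cambridge University Press, 1903.

[J] C. Jordan, *Mémoire sur les covariants des formes binaires*, J. Math. Pures Appl. (3) 2 (1876), 177–232; second memoir, ibid. 5 (1879), 345–378.

[KP] H. Kraft, C. Procesi, *Perpetuants: a lost treasure*, Int. Math. Res. Not. (2021).

[KW] H. Kraft, J. Weyman, *Degree bounds for invariants and covariants of binary forms*, preprint, 1999.

[L] J.-L. Lambert, *Une borne pour les générateurs des solutions entières positives d'une équation diophantienne linéaire*, C. R. Acad. Sci. Paris Sér. I 305 (1987), 39–40.

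[LO] R. Lercier, M. Olive, *Covariant algebra of the binary nonic and the binary decimic*, arXiv:1509.08749.
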